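\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\face}[4]{W\!\left(\begin{matrix}#1&#2\\#3&#4\end{matrix}\,\middle|\,z\right)}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\begin{document}

\title[The arctic curve of the elliptic height model]
{The arctic curve of Baxter's elliptic height model
with domain wall boundary conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study Baxter's elliptic solid-on-solid model with domain wall boundary
conditions and positive weights, at an arbitrary real crossing parameter.
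We determine:
{\bf 1.} The arctic curve, which is expressed through theta functions with two
different periods, and
{\bf 2.} The exact exponential rate of the probability that a height outside
this curve is not frozen.
A special case is the arctic curve of the three-colour model.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

\subsection{Domain walls in elliptic height models}
Foda, Wheeler and Zuparic \cite{fwz} imposed domain wall boundary conditions
(DWBC's) on two elliptic height models, and found that the domain wall
partition functions (DWPF's) are products of theta functions. They pointed out
that both models are fermionic, and therefore special, and they named
correlation functions as the next goal. The basic interacting example is
Baxter's solid-on-solid model \cite{baxter-sos, abf} at a general crossing
parameter. Its DWPF on an $L\times L$ lattice was written as a sum of $2^L$ or
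$L!$ terms by Rosengren \cite{rosengren} and by Pakuliak, Rubtsov and Silantyev
\cite{prs}. We ask how the heights of this model are distributed when $L$ is
large.

\subsection{Arctic curves}
DWBC's freeze the heights near the four corners of the lattice. The limiting
boundary of the frozen regions is the {\it arctic curve}. For free fermions it
was found in \cite{jps}, and in \cite{cj, bdt} for periodic and elliptic
weights. For the six-vertex model it was conjectured in \cite{cp, cpz}, derived
again by the heuristic tangent method in \cite{cs}, and proved at equal weights
by Aggarwal \cite{aggarwal}. The recent work \cite{edge} proves it for
$a,b\leq c$, along with results on fluctuations and large deviations. See also
\cite{liao}, and \cite{bufetov, bo} for limit shapes.

For interacting elliptic height models we know of no earlier result or
conjecture on the arctic curve. There are three obstacles. The DWPF is not an
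Izergin determinant. The weights depend on the heights themselves, in general
quasi-periodically. Finally, the level lines of the heights may attract each
other, and the monotone couplings used in \cite{aggarwal} are then not
available.

\subsection{Approximate factorization}
Our starting point is that the factorization found in \cite{fwz} persists at
every crossing parameter, up to a factor bounded by a power of $L$, once a
second theta function is introduced. The proof combines Rosengren's formula with
the discrete Coulomb gas expansion that Zinn-Justin \cite{zj} used for the
six-vertex model. We then compare DWPF's of different sizes with the weights of
the outermost level lines. The idea of such a comparison comes from the tangent
method \cite{cs} and its variational forms \cite{dgr, dr}. We turn it into
inequalities that need no monotonicity.

\subsection{Summary of results}
Theorem {\bf \ref{main}} gives:
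{\bf 1.} The arctic curve, as the envelope of the lines (\ref{lines}). With
probability exponentially close to one, all heights outside it are frozen, and
all heights inside it are a macroscopic distance away from their frozen values,
and
{\bf 2.} The exact decay rate (\ref{rate}) of the one-point function that
measures the failure of freezing outside the curve.
Corollary {\bf \ref{colour}} is the case of the three-colour model with any
unequal positive weights.

\subsection{Outline of paper}
Section {\bf 1} defines the model and its paths.
Section {\bf 2} describes the curve and states the theorem.
Section {\bf 3} proves the approximate factorization.
Section {\bf 4} estimates the weight of a bounded number of paths.
Section {\bf 5} deduces the theorem from four properties of the outer paths.
Section {\bf 6} treats the three-colour model, and Section {\bf 7} ends with
remarks. The only results that we take from the literature are classical theta
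function identities, the Yang-Baxter equation and Rosengren's formula.

\section{The height model}

\subsection{Elliptic functions}
Fix $r>1$ and $\tau>0$. The crossing parameter is $\pi/r$. With
$q=e^{-\pi\tau/r}$, set
\begin{equation}
[z]=\frac{r}{\pi}\,\frac{\theta_1(\pi z/r,q)}{\theta_1'(0,q)},
\qquad
\br{z}=\theta_4(\pi z/r,q).
\end{equation}
The function $[z]$ is odd, vanishes on $r\ZZ+\ii\tau\ZZ$, has derivative $1$ at
$0$, and satisfies $[r-z]=[z]>0$ for $0<z<r$. The function $\br{z}$ is even,
$r$-periodic and positive on $\RR$. We write $[z]_1$ and $\br{z}_1$ for the same
functions with $r$ replaced by $1$ and $\tau$ unchanged.

Let $\kappa=2\pi/\tau$. We use the classical Fourier series
\begin{align}
\varphi(z):=\frac{[z+r/2]}{[z][r/2]}
&=\kappa\sum_{s\in\kappa(\ZZ+1/2)}\frac{e^{-sz}}{1-e^{-rs}},
&&0<z<r,\label{phi}\\
\psi(z):=\frac{\br{z+1/2}_1}{[z]_1\br{1/2}_1}
&=\kappa\sum_{s\in\kappa(\ZZ+1/2)}\frac{e^{sz}}{1+e^{s}},
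&&0<z<1,\label{psi}\\
\frac{[z]'}{[z]}
&=\kappa\Big(\frac12-\frac zr\Big)
+\kappa\sum_{s\in\kappa\ZZ,\ s\neq0}\frac{e^{-sz}}{1-e^{-rs}},
&&0<z<r.\label{zeta}
\end{align}
Note that $\varphi$ has period $r$.

\subsection{Heights and DWBC's}
The lattice has $L\times L$ faces. Rows are numbered from the top and columns
from the left. The corner $(i,j)$, $0\leq i,j\leq L$, carries a height
$h_{ij}\in\lambda+\ZZ$, where $\lambda\in\RR$ is fixed. Adjacent heights differ
by $\pm1$. The DWBC's are
\begin{equation}
h_{0j}=h_{j0}=\lambda+j,\qquad h_{Lj}=h_{jL}=\lambda+L-j.
\end{equation}
Every state lies between the {\it frozen values}
\begin{equation}
h^-_{ij}=\lambda+|i-j|,\qquad h^+_{ij}=\lambda+\min(i+j,\,2L-i-j).
\end{equation}

\subsection{Weights and Yang-Baxter equation}
Row $i$ has rapidity $u_i$ and column $j$ has rapidity $v_j$. The face where
they meet has the parameter $z=z_{ij}=u_i-v_j$, and its weight is
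\begin{equation}\label{weights}
\begin{aligned}
\face{h}{h\pm1}{h\pm1}{h\pm2}&=1,\\
\face{h}{h\pm1}{h\mp1}{h}&=\frac{[z]}{[1-z]}\,
\frac{\br{h+1}^{1/2}\br{h-1}^{1/2}}{\br{h}},\\
\face{h}{h\pm1}{h\pm1}{h}&=\frac{[1]}{[1-z]}\,\frac{\br{h\pm z}}{\br{h}}.
\end{aligned}
\end{equation}
These are Baxter's weights, with the heights shifted by the half-period
$\ii\tau/2$. They are positive for all real $h$ when $0<z<1$.

Let $X_n(z)$ act on sequences of heights by replacing the $n$-th height $c$,
with neighbours $a$ and $d$, by $b$, with coefficient
$W\big(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\big|z\big)$. The Yang-Baxter
equation \cite{baxter-sos, abf} is
\begin{equation}\label{ybe}
X_n(z)X_{n+1}(z+z')X_n(z')=X_{n+1}(z')X_n(z+z')X_{n+1}(z).
\end{equation}

The weight of a state is the product of its face weights, and the DWPF $Z_L$ is
the sum over states. In the {\it homogeneous model}, $u_i=u\in(0,1)$ and
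$v_j=0$. The probability $\PP$ of a state is its weight divided by $Z_L$. The
model is homogeneous unless other rapidities are specified. Constants may depend
on $r$, $\tau$, $u$ and on quantities that have been fixed, but never on $L$ or
$\lambda$.

\subsection{Reflections}\label{reflections}
Multiply $W\big(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\big|z\big)$ by
$(\br{a}\br{d}/\br{b}\br{c})^{1/4}\,[1-z]/[1]$. The factors at interior corners
cancel, so $\PP$ does not change. The three weights become
\begin{equation}\label{symmetric}
\frac{[1-z]}{[1]}\,g(h),\qquad \frac{[z]}{[1]}\,g(h),\qquad
\frac{\br{h\pm z}}{\br{h}^{1/2}\br{h\pm1}^{1/2}},
\end{equation}
where $g(h)=(\br{h+1}\br{h-1})^{1/4}\br{h}^{-1/2}$, and in the first two $h$ is
the height that occurs twice. It follows that a horizontal or vertical
reflection, combined with $h\to-h$, maps the model with parameters $(u,\lambda)$
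to the model with parameters $(1-u,-\lambda-L)$. It is therefore enough to study
the top-left corner.

\subsection{Paths}
Put $\nu_{ij}=(\lambda+i+j-h_{ij})/2$. For $1\leq m\leq L$, the $m$-th
{\it path} crosses the edges whose endpoints have $\nu=m-1$ and $\nu=m$. It
enters at the bottom of column $m$, moves up and to the right, and leaves at the
right end of row $m$.

If the midpoint of an edge is at distance $J$ from the left side and $I$ from
the top, we call $J-I$ its {\it time} and $J+I$ its {\it depth}. A {\it step} of
a path crosses one face and increases the time by $1$. It changes the depth by
$-1$ if it goes straight up, by $+1$ if it goes straight to the right, and by
$0$ if it turns. We regard the $m$-th path as a depth function $p_m(t)$, linear
between steps. A state is then a family $p_1<p_2<\cdots<p_L$. The pointwise
maximum and minimum of two paths are paths. Two edges can be joined by a path if
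their depths differ by less than their times.

\subsection{The weight of a family of paths}
The weight of a step of the $m$-th path is the weight that its face would have
if no other path crossed it, with $\nu=m-1$ on the upper left side of the path.
A {\it contact} is a face crossed by two paths. Its weight is the product of the
two step weights and a correction factor. The weight of a family of paths, or of
pieces of paths, is the product of its step weights and the correction factors
of its contacts. For all $L$ paths together this is the weight of the state. Set
\begin{equation}
\rho(z)=\log\frac{[z]}{[1-z]}.
\end{equation}
The following facts are immediate from (\ref{weights}).

\begin{itemize}
\item[{\bf W1.}] For $z$ in a compact subset of $(0,1)$, step weights and
correction factors lie between two positive constants.
\item[{\bf W2.}] A straight run of steps has weight $\exp(\sum\rho(z)+O(1))$,
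where the sum is over its faces. Indeed, the factors $\br{h}$ telescope.
\item[{\bf W3.}] If the first $k$ paths, rows and columns are removed, the
remaining paths keep their weights, and they form a state of size $L-k$ with the
same $\lambda$.
\end{itemize}

\section{The arctic curve}

\subsection{Notation}
Define
\begin{equation}
\chi(z)=\log\frac{[z]_1}{[z]},\qquad
A(z)=-\chi'(z),\qquad
D(z)=A(z)+A(1-z).
\end{equation}
The function $\chi$ is even and analytic on $(-1,1)$, and $\chi(0)=0$. Since
$[1-z]_1=[z]_1$,
\begin{equation}\label{rhochi}
\rho(z)=\chi(1-z)-\chi(z),\qquad \rho'(z)=D(z)=D(1-z).
\end{equation}
Equation (\ref{zeta}), used with the periods $r$ and $1$, gives for $0<z<1$
\begin{equation}\label{series}
A(z)=\kappa\sum_{s\in\kappa\ZZ}M(s)\frac{\sinh sz}{2\sinh(s/2)},\qquad
D(z)=\kappa\sum_{s\in\kappa\ZZ}M(s)\,e^{s(z-1/2)},
\end{equation}
where $M(s)=\sinh((r-1)s/2)/\sinh(rs/2)$, and the terms $s=0$ are defined by
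continuity. Thus $A$ and $D$ are positive on $(0,1)$. Also $D(z)\to\infty$ at
both ends of this interval.

\subsection{A family of lines}
We place the corner $(i,j)$ at the point $(x,y)=(j/L,i/L)$. Consider the lines
$\ell_\alpha=0$, where
\begin{equation}\label{lines}
\boxed{\ \ell_\alpha(x,y)=x\,D(\beta)+y\,D(\alpha)-A(\alpha)-A(\beta),
\qquad \alpha,\beta>0,\quad \alpha+\beta=1-u.\ }
\end{equation}

\begin{lemma}\label{envelope}
The ratio $R=D(\beta)/D(\alpha)$ increases from $0$ to $\infty$ as a function of
$\alpha$, with non-zero derivative. The envelope of the lines $\ell_\alpha=0$ is
a strictly convex analytic arc from $(\sigma,0)$ to $(0,\sigma)$, where
$\sigma=A(1-u)/D(u)$. It is tangent to the axes at its ends. The open region
$\cC$ between the arc and the axes consists of the points with $x,y>0$ and
$\ell_\alpha(x,y)<0$ for some $\alpha$.
\end{lemma}

\begin{proof}
By Descartes' rule, a non-zero sum $\sum a_se^{s\alpha}$ has no more zeros in
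its interval of convergence, counted with multiplicity, than $(a_s)$ has changes
of sign. (For a suitable $s_0$, the operator
$e^{s_0\alpha}\partial_\alpha e^{-s_0\alpha}$ removes one change of sign and at
most one zero.)

By (\ref{series}), the coefficients of $D(\beta)-cD(\alpha)$ have the signs of
$e^{su}-c$. So this function has no double zero, and $R'\neq0$. The limits of
$R$ follow from the poles of $D$.

The coefficients of $\ell_\alpha(x,y)$ are $\kappa M(s)N(s)$, where
\begin{equation*}
2\sinh(s/2)\,N(s)=x\,e^{su}+(y-1)+(1-x)\,e^{s(u-1)}-y\,e^{-s}.
\end{equation*}
The right side has at most three real zeros, counted with multiplicity, and one
of them is $s=0$. Hence $N$ has at most two, and $\alpha\mapsto\ell_\alpha(x,y)$
has no triple zero for any real $x$ and $y$.

Write the lines as $y=B(R)-Rx$. The absence of triple zeros means that $B''$
never vanishes. Moreover $B/R\to\sigma$ as $R\to0$, and $B\to\sigma$ as
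$R\to\infty$. Therefore $B''<0$. The envelope is $(x,y)=(B',B-RB')$, which is
the graph of $y=\max_R(B(R)-Rx)$ for $0<x<\sigma$. All the assertions follow.
\end{proof}

\subsection{The theorem}
Replacing $u$ by $1-u$ replaces $\sigma$ by $1-\sigma$. Put the arc of Lemma
{\bf \ref{envelope}} in the top-left and bottom-right corners of the unit
square, and the arc for $1-u$ in the other two corners. The four arcs join to
form a closed convex curve $\cA$.

\begin{theorem}\label{main}
Let $r>1$, $\tau>0$, $0<u<1$ and $\lambda\in\RR$.

{\bf 1.} For each $\delta>0$ there is $c>0$ such that, for large $L$, the
following holds with probability at least $1-e^{-cL}$, simultaneously for all
corners at distance at least $\delta$ from $\cA$. Outside $\cA$, we have
$h_{ij}=h^+_{ij}$ in the top-left and bottom-right regions, and
$h_{ij}=h^-_{ij}$ in the other two. Inside $\cA$,
\begin{equation*}
h^-_{ij}+cL\leq h_{ij}\leq h^+_{ij}-cL.
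\end{equation*}

{\bf 2.} If $(j/L,i/L)\to(x,y)\in\cC$ as $L\to\infty$, then
\begin{equation}\label{rate}
\boxed{\ -\frac1L\log\PP\big(h_{ij}\neq h^+_{ij}\big)\ \longrightarrow\
\mathcal I(x,y)=\int_0^{1-u}\max\big(0,-\ell_\alpha(x,y)\big)\,d\alpha.\ }
\end{equation}
\end{theorem}

The function $\mathcal I$ is positive and continuous on $\cC$. The proof of the
theorem is completed in Section {\bf 5}.

\subsection{Time and depth coordinates}
Let $t=x-y$ and $d=x+y$. The top-left arc is the graph of a function
$d=\Gamma(t)$ for $|t|\leq\sigma$. Set $\Gamma(t)=|t|$ for
$\sigma\leq|t|\leq1$. Then $\Gamma$ is convex and continuously differentiable.
Put
\begin{equation}
\xi=u+\alpha=1-\beta,\quad \eta=u+\beta=1-\alpha,\quad
\mu=\frac{\rho(\xi)-\rho(\eta)}2,\quad
\Lambda=\frac{\rho(\xi)+\rho(\eta)}2.
\end{equation}
As $\alpha$ increases, $\mu$ increases from $-\infty$ to $\infty$, so $\Lambda$
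is an even function of $\mu$. We have $\Lambda'(\mu)=(R-1)/(R+1)$. By Lemma
{\bf \ref{envelope}}, $\Lambda$ is strictly convex and $\Lambda'$ maps $\RR$
onto $(-1,1)$. Also $\Lambda(\mu)-|\mu|\to\rho(u)$ as $|\mu|\to\infty$, and
\begin{equation}\label{linear}
x\rho(\xi)-y\rho(\eta)=\mu d+\Lambda(\mu)t.
\end{equation}
For a continuous function $f$ on $[-1,1]$, let $f^*(w)=\min_t(f(t)+wt)$. We
differentiate (\ref{linear}) in $\alpha$, and use that $\ell_\alpha=0$ is
tangent to the arc. This gives
\begin{equation}\label{support}
\ell_\alpha(x,y)=\frac{d\mu}{d\alpha}\,
\big(d+wt-\Gamma^*(w)\big),\qquad w=\Lambda'(\mu).
\end{equation}

\subsection{The free energy of a curve}
For $|w|\leq1$, and for $f$ with Lipschitz constant at most $1$, define
\begin{equation}
E(w)=\inf_\mu\big(\mu w+\Lambda(\mu)\big),\qquad
\cE(f)=\int_{-1}^1E(f'(t))\,dt.
\end{equation}
The function $E$ is continuous. For $|w|<1$, the infimum is attained at
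$\Lambda'(\mu)=-w$.

Take a {\it grid} $G=\{\mu_0>\cdots>\mu_N\}$, and let $w_b$ be the slope of the
chord of $\Lambda$ between $\mu_{b-1}$ and $\mu_b$. Suppose $f(\pm1)=1$. Let
$t_b$ minimize $f(t)+w_bt$ for $1\leq b\leq N$, and put $t_0=-1$, $t_{N+1}=1$.
The $w_b$ decrease, so the $t_b$ do not decrease. Summation by parts gives
\begin{multline}\label{parts}
\sum_{b=0}^N\Big(\mu_b\big(f(t_{b+1})-f(t_b)\big)+\Lambda(\mu_b)(t_{b+1}-t_b)\Big)\\
=\Lambda(\mu_0)-\mu_0+\Lambda(\mu_N)+\mu_N
+\sum_{b=1}^N(\mu_{b-1}-\mu_b)f^*(w_b)=:\cE_G(f).
\end{multline}

For a point $P=(x,y)\in\cC$, let $\Gamma_P$ be the greatest convex function
below $\Gamma$ whose graph contains $P$. It is obtained by replacing part of the
arc by the two tangents from $P$.

\begin{lemma}\label{energy}
If $f$ is convex, then $\cE_G(f)\to\cE(f)$ as the grid becomes wide and fine.
Moreover
\begin{equation}
\cE(\Gamma)=-2\chi(u),\qquad \cE(\Gamma)-\cE(\Gamma_P)=\mathcal I(P).
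\end{equation}
\end{lemma}

\begin{proof}
For convex $f$ we have $w_{b+1}\leq-f'\leq w_b$ on $(t_b,t_{b+1})$, where
$w_0=1$ and $w_{N+1}=-1$. So the left side of (\ref{parts}) tends to $\cE(f)$.
The right side contains a Riemann sum, and $0\leq f^*(w)\leq1-|w|$, with
$1-|\Lambda'|$ integrable. Hence
\begin{equation*}
\cE(f)=2\rho(u)+\int_\RR f^*(\Lambda'(\mu))\,d\mu.
\end{equation*}
For $f=\Gamma$, equation (\ref{support}) at $x=y=0$ turns the integral into
$\int(A(\alpha)+A(\beta))\,d\alpha=-2\chi(1-u)$. Now use (\ref{rhochi}).
Finally, $\Gamma_P^*(w)=\min(\Gamma^*(w),d+wt)$, where $(t,d)$ are the
coordinates of $P$. Together with (\ref{support}) this gives the last formula.
\end{proof}

\section{The domain wall partition function}

\subsection{Rosengren's formula}
In this section the rapidities are arbitrary, subject to $0<z_{ij}<1$. We use
Theorem {\bf 5.1} of \cite{rosengren} with $\eta=1/r$, $p=e^{-2\pi\tau/r}$,
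$x_i=-u_i$, $y_j=-v_j$, $\gamma=r/2$, and with $\lambda+\ii\tau/2$ in place of
$\lambda$. The weights there differ from (\ref{weights}) by the normalization
$[1-z]/[1]$, by factors that cancel in each state, and by phases whose product
is the same for all states. In our notation the theorem reads
\begin{equation}\label{ros}
Z_L=\frac{\br{\lambda+L}}{\br{\lambda+L+\frac r2-\sum_iz_{ii}}}\,
\frac{\prod_{i,j}[z_{ij}]}{\prod_{i<j}[u_i-u_j][v_j-v_i]}
\sum_{S\subseteq\{1,\dots,L\}}Q(\lambda+L-|S|)\det K^S.
\end{equation}
Here $Q(\lambda)=\br{\lambda+r/2}/\br{\lambda}$, and $K^S_{ij}$ equals
$\varphi(1-z_{ij})$ for $i\in S$ and $-\varphi(-z_{ij})$ for $i\notin S$.

\subsection{Approximate factorization}

\begin{proposition}\label{factor}
There is a constant $C$, which depends only on $r$ and $\tau$, such that
\begin{equation}\label{approx}
\Big|\log Z_L+\sum_{i,j}\chi(z_{ij})
-\sum_{i<j}\big(\chi(u_i-u_j)+\chi(v_i-v_j)\big)\Big|\leq C\log(2L).
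\end{equation}
\end{proposition}

\begin{proof}
By continuity we may assume that the $u_i$ are distinct and that the $v_j$ are
distinct. Expand $Q(\lambda)=\sum_nc_ne^{2\pi\ii n\lambda/r}$. Then $c_0>0$, and
the series converges absolutely for $|\mathrm{Im}\,\lambda|<\tau/2$. As in
Section {\bf 6} of \cite{rosengren}, the sum over $S$ becomes
$\sum_nc_ne^{2\pi\ii n(\lambda+L)/r}\Delta_n$, where
\begin{equation*}
\Delta_n=\det\big(\omega^n\varphi(1-z_{ij})-\varphi(-z_{ij})\big),
\qquad \omega=e^{-2\pi\ii/r}.
\end{equation*}
We compare $\Delta_n$ with the Frobenius determinant
\begin{equation}\label{frob}
\Delta=\det\psi(z_{ij})=\frac{\br{\frac12+\sum_iz_{ii}}_1}{\br{\frac12}_1}\,
\frac{\prod_{i<j}[u_i-u_j]_1[v_j-v_i]_1}{\prod_{i,j}[z_{ij}]_1}.
\end{equation}
By (\ref{phi}), an entry of $\Delta_n$ is the series (\ref{psi}) with each term
multiplied by
\begin{equation*}
g_n(s)=\frac{(1+e^s)(\omega^ne^{-s}-e^{-rs})}{1-e^{-rs}}.
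\end{equation*}
Since $r>1$ and $|s|\geq\kappa/2$, we have $g_0(s)>0$ and, uniformly in $n$,
\begin{equation*}
|g_n(s)|\leq1+Ce^{-c|s|},\qquad |\log g_0(s)|\leq Ce^{-c|s|}.
\end{equation*}
The Cauchy-Binet formula gives
\begin{equation*}
\Delta_n=\sum_{s_1<\cdots<s_L}\det(e^{s_au_i})\det(e^{-s_av_j})
\prod_{a=1}^L\frac{\kappa\,g_n(s_a)}{1+e^{s_a}},
\end{equation*}
and $\Delta$ is the same sum without the factors $g_n$. The products of two
determinants all have the same sign. The $s_a$ are distinct points of a lattice,
so $\sum_ae^{-c|s_a|}$ is bounded independently of $L$. Therefore
$|\Delta_n/\Delta|\leq C$ and $\Delta_0/\Delta\geq1/C$.

It follows that
$Y(\lambda)=\sum_nc_ne^{2\pi\ii n(\lambda+L)/r}\Delta_n/\Delta$ is $r$-periodic,
is holomorphic and bounded by a constant in $|\mathrm{Im}\,\lambda|<\tau/4$, and
has mean value at least a positive constant. By (\ref{ros}) and (\ref{frob}),
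$Y$ is positive on $\RR$, and the left side of (\ref{approx}) is
$|\log Y(\lambda)|+O(1)$. It remains to bound $Y$ from below.

The functions with the three properties just listed form a compact family that
does not contain $0$. Hence there are constants $n_0$ and $c>0$ such that, at
each real point, some derivative of $Y$ of order at most $n_0$ has modulus at
least $c$. By Taylor's formula, the maximum of $Y$ on
$[\lambda-\epsilon,\lambda+\epsilon]$ is at least $c'\epsilon^{n_0}$ for
$0<\epsilon\leq1$. On the other hand, each face weight has a bounded logarithmic
derivative in $\lambda$, so $|(\log Y)'|\leq CL^2$ on $\RR$. Taking
$\epsilon=L^{-2}$ gives $Y(\lambda)\geq c''L^{-2n_0}$.
\end{proof}

\subsection{The homogeneous model}
Here $\log Z_L=-L^2\chi(u)+O(\log L)$. By Lemma {\bf \ref{energy}},
\begin{equation}\label{ratio}
\log\frac{Z_L}{Z_{L-k}}=kL\,\cE(\Gamma)+O(k^2+\log L).
\end{equation}
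So each outer path contributes exactly the free energy of the curve $\Gamma$.

\section{A bounded number of paths}

\subsection{An upper bound}
Contacts may increase the weight of a family. The next lemma shows that this
gives no gain on the exponential scale.

\begin{lemma}\label{upper}
Fix $j$, and let $\mu_1,\dots,\mu_j$ be a monotone sequence in a fixed bounded
set. Consider the families of $j$ consecutive paths in the lattice that go from
depths $d_1<\cdots<d_j$ at time $t$ to depths $d_1'<\cdots<d_j'$ at time $t'$.
Their total weight is at most
\begin{equation}
L^C\exp\sum_{n=1}^j\Big(\mu_n(d_n'-d_n)+\Lambda(\mu_n)(t'-t)\Big).
\end{equation}
\end{lemma}

\begin{proof}
After a shift of $\lambda$, the paths are the first $j$ paths. Reflection in the
main diagonal preserves depths and weights and reverses time, and $\Lambda$ is
even. So we may assume $\mu_1\geq\cdots\geq\mu_j$. Let $\xi_1\geq\cdots\geq\xi_j$
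and $\eta_n=1+u-\xi_n$ be the corresponding parameters.

Place the paths in a larger homogeneous square, of side $O(L)$, whose boundary
they cannot reach. A {\it staircase} is a sequence of edges that runs right and
down from its top-left to its bottom-right corner. Give the horizontal edges of
a staircase rapidity $0$, and the vertical edges rapidity $u$. Suppose that $j$
of its edges are crossed by paths. Let $F$ be the partition function of an
auxiliary lattice with one column for each edge of the staircase, and with $j$
rows of rapidities $\xi_1,\dots,\xi_j$ from the top. Its bottom heights are
those along the staircase. No path crosses its top or left side, so all $j$
paths leave on the right. ($F$ is an elliptic weight function in the sense of
\cite{tv}.) The face parameters are $\xi_n$ and $\xi_n-u$, so all weights are
positive.

Move the staircase across one face, from its left and bottom edges to its top
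and right edges. Attach this face below the auxiliary lattice of the new
staircase. By (\ref{ybe}) it slides through the $j$ rows, and exchanges two
columns. At the top no path crosses it, so its weight is $1$. Thus $F$ for the
old staircase is the sum, over the states of the face, of the face weight times
$F$ for the new staircase.

Let $F_t(\mathbf d)$ be the value of $F$ for the staircase through the edges of
time $t$, and let $T(\mathbf d,\mathbf d')$ be the total weight in the lemma.
Repeating the move gives
\begin{equation}\label{harmonic}
F_t(\mathbf d)=\sum_{\mathbf d'}T(\mathbf d,\mathbf d')\,F_{t'}(\mathbf d'),
\qquad\text{so}\qquad
T(\mathbf d,\mathbf d')\leq F_t(\mathbf d)/F_{t'}(\mathbf d').
\end{equation}

We now estimate $F$. Each path in the auxiliary lattice climbs at most $j$ rows.
So there are at most $L^C$ states, and each consists of $O(1)$ horizontal runs
and $O(1)$ other steps. Take a column of rapidity $v$ that lies to the right of
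exactly $n$ entry points and is crossed by horizontal runs only. By {\bf W2}, it
contributes $\sum\rho(\xi_a-v)$ to the logarithm of the weight, summed over the
$n$ occupied rows. As $\rho$ is increasing, this is largest when the top $n$
rows are occupied. That happens in all such columns at once if, for each $n$,
the $n$-th path climbs directly to row $n$.

After an edge with midpoint $(J,I)$, the staircase has $\mathrm{const}-J$
horizontal edges and $\mathrm{const}-I$ vertical edges, up to $O(1)$. Using
$\rho(\xi_n-u)=-\rho(\eta_n)$ and (\ref{linear}), we find
\begin{equation}\label{Fsize}
\log F_t(\mathbf d)=\mathrm{const}-\sum_n\big(\mu_nd_n+\Lambda(\mu_n)t\big)+O(\log L),
\end{equation}
where the constant does not depend on $t$ or $\mathbf d$. Substitute this in
(\ref{harmonic}).
\end{proof}

For $j=1$ the auxiliary lattice has a single state, and the error in
(\ref{Fsize}) is $O(1)$.

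\subsection{A lower bound}

\begin{lemma}\label{lower}
Fix $\epsilon>0$ and $w_0<1$. There is a constant $b$ with the following
property. Suppose that two edges are a time $n\geq b$ apart, and that the
segment between them has slope $w$ with $|w|\leq w_0$. Then the paths that join
them, and stay within depth $b$ of the segment, have total weight at least
$\exp((E(w)-\epsilon)n)$.
\end{lemma}

\begin{proof}
Choose $\mu$ with $\Lambda'(\mu)=-w$, and let $F^\mu$ be the function $F$ for
$j=1$. By (\ref{harmonic}), step weights multiplied by
$F^\mu_{t+1}(d')/F^\mu_t(d)$ are the transition probabilities of a Markov chain.
For any $\mu'$, the ratio $F^{\mu'}/F^\mu$ is a positive martingale for this
chain.

Take a large $n_0$ and $\mu'=\mu\pm n_0^{-1/2}$. Suppose that the depth changes
by $\delta d$ in time $\delta t\leq n_0$. By (\ref{Fsize}), the logarithm of the
martingale changes by $\mp n_0^{-1/2}(\delta d-w\,\delta t)+O(1)$. By Doob's
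inequality, with probability at least $1/2$ the chain stays within $C\sqrt{n_0}$
of the line of slope $w$ for $n_0$ steps. Again by (\ref{Fsize}), these
trajectories have total weight at least $\exp(n_0E(w)-C'\sqrt{n_0})$.

Since $|w|\leq w_0$, another $O(\sqrt{n_0})$ steps bring each trajectory to a
prescribed edge next to the segment. Repeat this block, and reach the endpoint
with $O(n_0)$ prescribed steps. By {\bf W1}, the total weight is at least
$\exp(nE(w)-Cn/\sqrt{n_0}-Cn_0)$. Choose first $n_0$ and then $b$ large.
\end{proof}

\subsection{Curves}\label{curves}
We also apply Lemma {\bf \ref{lower}} to the sides of an inscribed polygon. Let
$f$ be piecewise $C^1$ on a compact interval, with $\sup|f'|<1$, and let
$\epsilon>0$. For large $L$, the paths within depth $\epsilon L$ of the graph of
$Lf(\cdot/L)$ have total weight at least $\exp(L\int E(f')-\epsilon L)$. Their
endpoints may be prescribed within $O(1)$ of the graph. With free endpoints, the
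bound holds uniformly for all subintervals and all translates in depth.

\section{The outer paths}

\subsection{Properties of the outer paths}
Let $f_m(t)=p_m(Lt)/L$, extended to $[-1,1]$ by constants. Theorem
{\bf \ref{main}} will follow from four properties. In each of them, $L$ is
sufficiently large.

\subsubsection{Property 1: Many paths reach each tangent}
{\it Given $\alpha$ and $\delta>0$, there is $c>0$ such that, for $m\leq cL$,
the $m$-th path stays in the half-plane $\ell_\alpha\geq\delta$ with probability
at most $e^{-cL^2}$.} By (\ref{support}), a bound of the same form holds for the
event $f_m^*(w)\geq\Gamma^*(w)+\delta$, for any fixed $|w|<1$.

\begin{proof}
First let $m=1$, and call the event $\mathcal B$. We may assume that $\delta$ is
small. Add $k$ rows of rapidity $\xi-\epsilon$ at the top of the lattice, and
$k$ columns of rapidity $u-\eta$ on the left. The new faces have parameters
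$\xi-\epsilon$, $\eta$ and $1-\epsilon$, all in $(0,1)$. Let $Z'$ be the DWPF of
the enlarged lattice, and put $\Phi(z)=\chi(z-u)-\chi(z)$. Proposition
{\bf \ref{factor}} gives
\begin{equation*}
\log(Z'/Z_L)=kL\big(\Phi(\xi-\epsilon)+\Phi(\eta)\big)+O(k^2+\log L).
\end{equation*}
From (\ref{rhochi}),
\begin{equation*}
\Phi(\xi)+\Phi(\eta)=\rho(\xi)+\rho(\eta),\qquad
\Phi'(\xi)=D(\beta)-A(\alpha)-A(\beta).
\end{equation*}

We bound $Z'$ from below by adding $k$ paths to each state in $\mathcal B$. Let
$b$ be given by Lemma {\bf \ref{lower}}, with $\epsilon^2$ in place of
$\epsilon$. In the band $\delta/3\leq\ell_\alpha\leq2\delta/3$, choose $k$
segments parallel to its sides, at least $2b+10$ lattice units apart. This is
possible if $k/L$ is small. The $n$-th segment, counted from the corner, runs
from $(0,y_n)$ to $(x_n,0)$.

The $n$-th new path climbs the $n$-th new column, and turns right to reach
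$(0,y_n)$. It follows its segment within depth $b$, climbs to the $n$-th new
row, and follows that row to the end. These paths have no contacts with each
other or with the old paths. By {\bf W3}, the old paths keep their weights. By
{\bf W1}, {\bf W2}, Lemma {\bf \ref{lower}} and (\ref{linear}), the logarithm of
the total weight of the choices for the $n$-th path is at least
\begin{equation*}
L\Big((1-y_n)\rho(\eta)+\big(x_n\rho(\xi)+y_n\rho(\eta)-2\epsilon^2\big)
+(1-x_n)\rho(\xi-\epsilon)\Big)-O(k).
\end{equation*}
The product of these $k$ total weights, times $\PP(\mathcal B)Z_L$, is at most
$Z'$. We expand in $\epsilon$ and note that
$\Phi'(\xi)-(1-x_n)\rho'(\xi)=\ell_\alpha(x_n,0)\geq\delta/3$. The result is
\begin{equation*}
\log\PP(\mathcal B)\leq-kL\big(\epsilon\delta/3-C\epsilon^2\big)+O(k^2+\log L),
\end{equation*}
where $C$ does not depend on $\epsilon$, and no constant depends on $k$. Fix a
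small $\epsilon$, and then take $k$ to be a small multiple of $L$. This gives
$\PP(\mathcal B)\leq e^{-c_1L^2}$.

For general $m$, remove the first $m-1$ paths. Their number of choices, their
weights and the ratio $Z_{L-m+1}/Z_L$ are all at most $e^{CmL}$. If $m/L$ is
small, the first path of the remaining state stays in $\ell_\alpha\geq\delta/2$,
in the coordinates of the smaller lattice. So the probability is at most
$e^{CmL-c_2L^2}$, which suffices.
\end{proof}

\subsubsection{Property 2: Few paths cross the curve}
{\it Given $\delta>0$ and $K$, there is $k$, independent of $L$, such that
$\PP\big(\min_t(f_k(t)-\Gamma(t))\leq-\delta\big)\leq e^{-KL}$.}

\begin{proof}
Suppose that $f_k(t)\leq\Gamma(t)-\delta$ for some $t$. Then
$f_k^*(w)\leq\Gamma^*(w)-\delta/2$ whenever $|w+\Gamma'(t)|\leq\delta/4$. The
set of $\mu$ for which $\Lambda'(\mu)$ lies in such an interval has measure
bounded below in terms of $\delta$.

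Fix a sufficiently wide and fine grid $G$. By Property {\bf 1}, we may discard
an event of probability $O(e^{-cL^2})$ and assume that
$f_k^*(w_b)\leq\Gamma^*(w_b)+\epsilon$ for all $b$, where $\epsilon$ is as small
as we like. The right side of (\ref{parts}) and Lemma {\bf \ref{energy}} then
give
\begin{equation}\label{deficit}
\cE_G(f_k)\leq\cE(\Gamma)-c_1,
\end{equation}
where $c_1>0$ depends on $\delta$ but not on $k$.

We bound the total weight of the first $k$ paths subject to (\ref{deficit}). The
steps outside the time range of $p_k$ contribute a factor $e^{O(k^2)}$. Fix the
times $t_b$ in (\ref{parts}) for $f=f_k$, and the depths of the $k$ paths at
these times. There are at most $L^C$ choices. Between $t_b$ and $t_{b+1}$, apply
Lemma {\bf \ref{upper}} with all parameters equal to $\mu_b$. After summation by
parts, the depths at time $t_b$ appear with the positive coefficient
$\mu_{b-1}-\mu_b$. Since $p_m\leq p_k$ for $m\leq k$, the total weight is at
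most $L^C\exp\big(kL(\cE(\Gamma)-c_1)\big)$.

The $k$-th path has at most $2L$ contacts with the next one. They contribute at
most $e^{C_0L}$, where $C_0$ does not depend on $k$. The remaining paths
contribute at most $Z_{L-k}$. By (\ref{ratio}), the probability of
(\ref{deficit}) is at most $L^Ce^{(C_0-kc_1)L}$. Take $k$ large.
\end{proof}

\subsubsection{Property 3: An upper bound for the first path}
{\it Let $P\in\cC$ have time $t_P$ and depth $d_P$. Then
$\PP(f_1(t_P)\leq d_P)\leq\exp(-L\,\mathcal I(P)+o(L))$.}

\begin{proof}
We condition on the part of the state that lies deeper than a suitable cut, and
estimate the rest.

\smallskip\noindent{\it The cut.}
Fix a small $\epsilon>0$. By Property {\bf 2}, there is $k$ such that
$f_k>\Gamma-\epsilon$, except with probability $e^{-(\mathcal I(P)+1)L}$. For
each integer $n\in[2\epsilon L,3\epsilon L]$, consider the cut
$\gamma(t)=L\Gamma(t/L)-n$. The first $k$ paths cross at most $2kL$ edges, and
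each edge is within depth $5$ of at most $11$ cuts. Hence, outside the
exceptional event, some cut has at most $N=\lceil30k/\epsilon\rceil$ crossed
edges within depth $5$.

Fix a cut. The {\it data} of a state are the values $\max(p_m(t),\gamma(t))$,
for all $m$ and all lattice times $t$. An {\it excursion} is a maximal piece of
a path, on a time interval $[a,b]$ with $b-a\geq2$, such that $p_m<\gamma$ at
all interior lattice times. The data determine the endpoints of the excursions
and all other steps. Call the data {\it good} if only paths with $m<k$ have
excursions, and at most $N$ crossed edges have depth in $[\gamma,\gamma+5]$.
There are $O(L)$ cuts, so it is enough to bound the conditional probability of
$f_1(t_P)\leq d_P$, uniformly over cuts and good data.

Good data have at most $N$ excursions, and allow at most $N$ contacts between an
excursion and a fixed step. Up to a bounded factor, the conditional law is
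therefore proportional to the weight of the family of excursions. This family
is {\it admissible}: it has the given endpoints, is strictly ordered, and has
depth less than $\gamma$ at interior times. The time interval of an excursion of
$p_{m+1}$ lies in that of an excursion of $p_m$. So at any time, the excursions
present belong to consecutive paths $p_1,\dots,p_j$. Since $p_m(t)\geq|t|$, all
excursions take place in $L\cJ$, where $\cJ\subset(-\sigma,\sigma)$ is a compact
interval that depends on $\epsilon$. On $\cJ$ we have $\sup|\Gamma'|<1$. Put
\begin{equation*}
H=\sum_{\text{excursions}}\int_a^bE(\gamma'(t))\,dt.
\end{equation*}
Let $\epsilon'>0$ be much smaller than $\epsilon$. The constants in
$O(\epsilon'L)$ below may depend on $\epsilon$ and $k$.

\smallskip\noindent{\it The denominator.}
Fix one admissible family $p$. For an excursion of $p_m$ on $[a,b]$, fix a path
$V$ within depth $3$ of the function
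\begin{equation*}
\max\big(\gamma(a)-(t-a),\ \gamma(b)-(b-t)\big)+10m.
\end{equation*}
Let $\pi$ be any path on $[a,b]$ within depth $\epsilon'L$ of
$\gamma-3(k-m)\epsilon'L$. Replace the excursion by $\max(\pi,\min(p_m,V))$. The
paths $V$ of nested excursions are strictly ordered, because $|\gamma'|\leq1$.
So are the paths $\pi$. Hence the new family is admissible.

As $\sup_\cJ|\Gamma'|<1$, the new excursion coincides with $\pi$ except within
time $O(\epsilon'L)$ of its ends. The paths $\pi$ have no contacts with each
other. So passing from the paths $\pi$ to the new family changes the weight by a
factor $e^{O(\epsilon'L)}$, and is at most $e^{O(\epsilon'L)}$ to one. By
Subsection {\bf \ref{curves}}, the admissible families have total weight at
least
\begin{equation}\label{denominator}
\exp\big(H-O(\epsilon'L)\big).
\end{equation}

\smallskip\noindent{\it The numerator.}
Let $t_-<t_P<t_+$ be the times at which the two tangents from $P$ touch the arc,
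and enlarge $\cJ$ to contain them. Define the decreasing function $\mu_*$ on
$L\cJ$ by $\Lambda'(\mu_*)=-\gamma'$. Let $\bar\mu$ be a non-increasing step
function within $\epsilon'$ of $\mu_*$, with a bounded number of jumps. Let
$\tilde\mu$ equal $\bar\mu(Lt_-)$ on $(Lt_-,Lt_P)$, equal $\bar\mu(Lt_+)$ on
$(Lt_P,Lt_+)$, and equal $\bar\mu$ elsewhere. We round all jumps to lattice
times.

If $f_1(t_P)\leq d_P$, then $p_1$ has an excursion that contains the time
$Lt_P$. We use $\tilde\mu$ for this excursion, and $\bar\mu$ for all the others.
Split time at the jumps and at the endpoints of excursions. Fix the depths at
the splitting times, in at most $L^C$ ways. Apply Lemma {\bf \ref{upper}} on
each interval. Its hypothesis holds, because only the first parameter can differ
from the rest. An excursion $p$ with step function $\mu$ contributes the
exponent
\begin{equation}\label{exponent}
\int_a^b\big(\mu\gamma'+\Lambda(\mu)\big)\,dt+\int_a^b\mu\,(p-\gamma)'\,dt.
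\end{equation}
Up to $O(1)$, the second integral is the sum of the values of $p-\gamma$ at the
jumps of $\mu$, each multiplied by the size of the jump. It is therefore at most
$O(1)$.

For $\mu=\bar\mu$, it follows that (\ref{exponent}) is at most
$\int_a^bE(\gamma')\,dt+O(\epsilon'L)$. For $\mu=\tilde\mu$, we keep the term of
the jump at $Lt_P$, where $p-\gamma\leq L(d_P-\Gamma(t_P)+3\epsilon)+O(1)$. We
also use $\tilde\mu\gamma'+\Lambda(\tilde\mu)\geq E(\gamma')$ to enlarge the
range of integration. So (\ref{exponent}) exceeds $\int_a^bE(\gamma')\,dt$ by at
most
\begin{multline*}
\int_{Lt_-}^{Lt_+}\big(\tilde\mu\gamma'+\Lambda(\tilde\mu)-E(\gamma')\big)\,dt\\
+L\big(d_P-\Gamma(t_P)+3\epsilon\big)\big(\bar\mu(Lt_-)-\bar\mu(Lt_+)\big)
+O(\epsilon'L).
\end{multline*}
On $(Lt_-,Lt_+)$, the function $\tilde\mu$ is within $\epsilon'$ of the
parameter at which the infimum $E(\Gamma_P')$ is attained. Integrating
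$\tilde\mu\,(\Gamma_P-\Gamma)'$ by parts, we see that the last expression is at
most
\begin{equation*}
L\big(\cE(\Gamma_P)-\cE(\Gamma)\big)+C_P\,\epsilon L+O(\epsilon'L),
\end{equation*}
where $C_P$ does not depend on $\epsilon$. By Lemma {\bf \ref{energy}}, the
admissible families with $f_1(t_P)\leq d_P$ have total weight at most
\begin{equation*}
\exp\big(H-L\,\mathcal I(P)+C_P\,\epsilon L+O(\epsilon'L)\big).
\end{equation*}
Divide by (\ref{denominator}). Then let $L\to\infty$, $\epsilon'\to0$ and
$\epsilon\to0$, in this order.
\end{proof}

The function $f_1$ is $1$-Lipschitz and $f_1(t)\geq|t|$. So Property {\bf 3},
applied to finitely many points $P$, gives for each $\epsilon>0$ a constant
$c>0$ such that
\begin{equation}\label{outer}
\PP\big(f_1\geq\Gamma-\epsilon\ \text{ on }[-1,1]\big)\geq1-e^{-cL}.
\end{equation}

\subsubsection{Property 4: A lower bound for the first path}
{\it For $P\in\cC$, we have
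$\PP(f_1(t_P)\leq d_P)\geq\exp(-L\,\mathcal I(P)-o(L))$.}

\begin{proof}
By {\bf W3} and (\ref{outer}), the choices of $p_2,\dots,p_L$ with
$f_2\geq\Gamma-\epsilon$ have total weight at least $Z_{L-1}/2$. Let
$f(t)=\max(|t|,\Gamma_P(t)-3\epsilon)$. Where $f(t)=|t|$, let $p_1$ run straight
along the first column or the first row. On the remaining interval
$\sup|f'|<1$, and there we let $p_1$ follow $Lf(\cdot/L)$ within depth
$\epsilon L$. For small $\epsilon$, such a path has $f_1(t_P)\leq d_P$ and has
no contact with $p_2$. By {\bf W2} and Subsection {\bf \ref{curves}}, these
paths have total weight at least $\exp(L\cE(f)-2\epsilon L)$. Now
$\cE(f)\to\cE(\Gamma_P)$ as $\epsilon\to0$. The claim follows from (\ref{ratio})
and Lemma {\bf \ref{energy}}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We have $\nu_{ij}\geq m$ if and only if $p_m(j-i+\frac12)<i+j$. In $\cC$, the
condition $h_{ij}=h^+_{ij}$ means $\nu_{ij}=0$. Part {\bf 2} therefore follows
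from Properties {\bf 3} and {\bf 4} and the continuity of $\mathcal I$. The
assertion of Part {\bf 1} about the top-left region outside $\cA$ is
(\ref{outer}).

Next take a point with time $t$ and depth $d\geq\Gamma(t)+\delta$. There is
$t_1\in(-\sigma,\sigma)$ with $\Gamma(t_1)+|t-t_1|\leq d-\delta/2$, and finitely
many values of $t_1$ suffice for all such points. Let $w=-\Gamma'(t_1)$, fix a
small $\epsilon$, and let $m=\lfloor cL\rfloor$ with $c$ small. By
(\ref{outer}) and Property {\bf 1}, except with exponentially small probability,
\begin{equation*}
f_m\geq\Gamma-\epsilon,\qquad f_m^*(w)\leq\Gamma^*(w)+\epsilon.
\end{equation*}
The function $\Gamma(t')+wt'$ has its only minimum at $t'=t_1$. So for small
$\epsilon$, the minimum that defines $f_m^*(w)$ is attained close to $t_1$, and
$f_m(t_1)\leq\Gamma(t_1)+\delta/4$. Hence $f_m(t)\leq d-\delta/4$, and
$\nu\geq m$ at the given point.

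This shows that $h_{ij}\leq\lambda+i+j-2m$ at all corners inside $\cA$ at
distance at least $\delta$ from it. The reflections of Subsection
{\bf \ref{reflections}} give the corresponding statements for the other three
arcs. Together they prove Part {\bf 1}. \qed

\section{The three-colour model}

\subsection{Colourings}
Reducing $h_{ij}-\lambda$ modulo $3$ identifies the states with colourings of
the corners, in which adjacent corners have different colours. In the
three-colour model \cite{baxter-colour}, each corner of colour $a$ has a weight
$t_a>0$. Rosengren \cite{rosengren, rosengren-colour} studied this model with
DWBC's, as a special case of the solid-on-solid model. We include the short
verification that his parametrization is covered by (\ref{weights}).

\subsection{The arctic curve}

\begin{corollary}\label{colour}
If $t_0,t_1,t_2$ are not all equal, then Theorem {\bf \ref{main}} holds for the
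three-colour model, with $r=3/2$, $u=1/2$, and a value of $\tau$ that depends
only on $(t_0t_1+t_0t_2+t_1t_2)^3/(t_0t_1t_2)^2$.
\end{corollary}

\begin{proof}
For $r=3/2$ we have $[1/2]=[1]$ and $\br{h\pm1/2}=\br{h\mp1}$. The product
$\br{h-1}\br{h}\br{h+1}$ is the same for all $h\in\lambda+\ZZ$. At $z=1/2$, each
weight in (\ref{symmetric}) equals this product times $\prod\br{h'}^{-3/4}$,
where $h'$ runs over the four corners of the face. So the model is the
three-colour model with $t_a=\br{\lambda+a}^{-3}$.

Put $U_a=t_a^{-1/3}$ and $\Theta=(U_0^3+U_1^3+U_2^3)/(U_0U_1U_2)$. Then
$\Theta^3$ is the ratio in the statement. For $U_a=\br{\lambda+a}$, the function
$\Theta$ is elliptic in $\lambda$, with periods $1/2$ and $\ii\tau$ and at most
one simple pole per cell. It is therefore independent of $\lambda$. It tends to
$3$ as $\tau\to\infty$, and it exceeds $2\br{1/2}/\br{0}$, which tends to
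$\infty$ as $\tau\to0$. So it takes every value greater than $3$.

As a function of the logarithms of the ratios $U_a/U_0$, $\Theta$ is proper and
strictly convex, with minimum $3$ at equal weights. Each higher level set is a
simple closed curve, on which the cyclic permutation of colours has no fixed
point. As $\lambda$ varies, we trace a compact connected subset of this curve
that is invariant under the permutation. It must be the whole curve. Hence all
unequal positive weights occur, up to a common factor.
\end{proof}

The remaining case, of equal weights, is Aggarwal's theorem \cite{aggarwal}.

\section{Remarks}

At $r=2$ the model is the Felderhof-type model of \cite{fwz} without external
fields, and $[z]_1$ is proportional to $[z][1-z]$. Proposition
{\bf \ref{factor}} then reproduces the product formula of \cite{fwz}, up to a
bounded factor. For other $r$, the two theta functions have different periods,
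$r$ and $1$. If $r$ is rational, the coefficients in (\ref{lines}) are still
elliptic functions of $\alpha$ for a common lattice, so the four arcs are
algebraic. This includes the three-colour model.

Two limits provide checks, although they lie outside the range of Theorem
{\bf \ref{main}}. As $\tau\to\infty$, the weights become those of the disordered
six-vertex model, $A(z)$ tends to $\frac\pi r\cot\frac{\pi z}r-\pi\cot\pi z$,
and (\ref{lines}) gives the curve of \cite{cp}. For example, at $r=3/2$ and
$u=1/2$, the midpoint of the arc is $x=y=A(\frac14)/D(\frac14)\to1-\sqrt3/2$,
which lies on the arctic ellipse of alternating sign matrices. As $r\to\infty$,
$M(s)$ tends to $e^{-|s|/2}$, and (\ref{lines}) takes the form of the
antiferroelectric curve of \cite{cpz}.

We have not determined the limit shape inside $\cA$, or the fluctuations of the
first path. By analogy with \cite{cj, bdt, edge}, we expect a flat central
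region, and Airy fluctuations of order $L^{1/3}$ along $\cA$. Both questions
remain open for $r\neq2$.

\end{document}
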